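\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\seam}{\mathfrak{h}}
\newcommand{\ray}{\mathbf{a}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\car}{car}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\st}{st}

\begin{document}

\title[Divergence of nonpositively curved four-manifolds]{Nonpositively curved four-manifolds whose divergence is neither polynomial nor exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct closed Riemannian $4$--manifolds of nonpositive sectional curvature whose fundamental groups have divergence $r^4/(\log r)^k$, for every integer $k\geq1$. We also construct one whose divergence lies between $r^{3+\epsilon}$ and $r^{4-\epsilon}$ for some $\epsilon>0$. The same rates occur as lower relative divergence with respect to a closed geodesic. This answers questions of Behrstock--Dru\c{t}u and Brady--Tran about $\CAT(0)$ groups within the class of smooth manifolds, where Gromov first raised the problem, and in the smallest possible dimension.
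\end{abstract}

\subjclass[2020]{20F65, 20F67, 53C23}
\maketitle

\section{Introduction}

The divergence of a group, defined by Gersten \cite{Ger1}, measures how long it takes to travel around a ball of radius $r$. Gromov \cite[6.B$_2$]{Gro} expected geodesics in the universal cover of a closed Riemannian manifold of nonpositive curvature to diverge either linearly or exponentially. Graph manifolds turned out to have quadratic divergence (see Gersten \cite{Ger2} and Kapovich--Leeb \cite{KL}). Later Macura \cite{Mac} and Behrstock--Dru\c{t}u \cite{BD} built $\CAT(0)$ groups with polynomial divergence of every degree. Dani--Thomas \cite{DT} found such examples among right-angled Coxeter groups, and Levcovitz \cite{Lev} proved that one-ended groups in that class always have polynomial or exponential divergence. Brady--Tran obtained non-integer exponents for finitely presented groups \cite{BT1} and for finitely presented subgroups of $\CAT(0)$ groups \cite{BT2}.

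Behrstock--Dru\c{t}u \cite[Question 1.3]{BD} asked whether the divergence of a $\CAT(0)$ group can lie strictly between $r^n$ and $r^{n+1}$. Brady--Tran \cite[Question 1.1]{BT2} asked whether it can be anything other than polynomial or exponential. We answer both questions with closed Riemannian manifolds. This class is much more restrictive than that of $\CAT(0)$ groups: even a closed locally $\CAT(0)$ $4$--manifold need not be homotopy equivalent to a Riemannian manifold of nonpositive curvature \cite{DJL}.

\subsection{Upper divergence}

We write $Div(G)$ for Gersten's divergence, which is called upper divergence in \cite{Tran}.

\begin{thm}\label{i1}
\
\begin{enumerate}
\item For each integer $k\geq1$ there is a closed smooth Riemannian $4$--manifold $M$ of nonpositive sectional curvature such that
\[Div(\pi_1M)\sim\frac{r^4}{(\log r)^k}.\]
\item There are $\epsilon>0$ and a closed smooth Riemannian $4$--manifold $M$ of nonpositive sectional curvature such that
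\[r^{3+\epsilon}\preceq Div(\pi_1M)\preceq r^{4-\epsilon}.\]
\end{enumerate}
\end{thm}

The dimension is optimal, since by \cite{Ger2,KL} and geometrization the divergence of a closed nonpositively curved $3$--manifold is linear, quadratic or exponential. In (2) we do not determine the exact function.

Here is the mechanism. We start with a Rips extension $1\to N\to\Gamma_0\to Q\to1$ in which $\Gamma_0$ is hyperbolic and $Q$ contains a distorted element $c$. We build flats into the manifold so that, outside a ball of radius $r$, following a generator of $N$ costs about $r$ and following any other generator of $\Gamma_0$ costs about $r^2$. Following a lift of $c$ for $r$ steps then costs less than $r^3$, because powers of $c$ are short in $Q$. The saving is limited, because shortcuts in $Q$ lift to exponentially long paths in $\Gamma_0$. A final splitting along this lift multiplies the cost by $r$. This last step is Macura's \cite{Mac}, and the idea of feeding a distortion function into it is due to Brady--Tran \cite{BT1}. Their distorted element lies in the group itself, which is impossible in nonpositive curvature; ours lies in a quotient of a subgroup.

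\subsection{Lower relative divergence}

Tran \cite{Tran} introduced the lower relative divergence $div(G,H)$ of a pair of groups. He showed that every polynomial and the exponential function occur with $G$ a $\CAT(0)$ group and $H$ infinite cyclic. Our manifolds give further values.

\begin{thm}\label{i2}
For each manifold $M$ constructed in Theorem~\ref{i1} there is an infinite cyclic subgroup $H$ of $\pi_1M$ such that $div(\pi_1M,H)$ satisfies the estimates stated there for $Div(\pi_1M)$.
\end{thm}

\subsection{Overview}

Section~\ref{prelim} collects background. In Section~\ref{poly}, we develop operations on right-angled manifolds with corners that preserve smooth nonpositive curvature. In Section~\ref{constr}, we use them to build the manifolds. In Section~\ref{squares}, we pass to a cube complex and locate its flat pieces. The upper and lower bounds are proved in Sections~\ref{upper} and \ref{lower}, and the two theorems are deduced in Section~\ref{final}.

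\section{Preliminaries}\label{prelim}

In this section, we fix definitions and record some facts about hyperbolic graphs, cube complexes and the $600$--cell. Throughout the paper $C$ denotes a large constant that may change from line to line.

\subsection{The notions of divergence}

We write $f\preceq g$ if $f(r)\leq Cg(Cr)+Cr$ for all large $r$, and $f\sim g$ if also $g\preceq f$.

\begin{defn}
Let $G$ be a one-ended finitely generated group with a fixed Cayley graph, and let $\rho\in(0,1]$. Let $\delta_\rho(r)$ be the supremum of the finite distances, measured in the complement of the open ball $B(1,\rho r)$, between points of the sphere of radius $r$. The family $\{\delta_\rho\}$ is the \emph{divergence} $Div(G)$. An estimate for $Div(G)$ means that estimate for $\delta_\rho$ for all small $\rho$.

For $g\in G$ of infinite order, $div_g(r)$ is the least length of a path outside $B(1,r)$ from a negative power of $g$ to a positive power of $g$.
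\end{defn}

The \emph{lower relative divergence} $div(G,H)$ is the family of functions $\sigma^n_\rho(r)$ giving the least length of a path outside the $\rho r$--neighborhood of $H$ between two points that are at distance $r$ from $H$, at distance at least $nr$ from each other, and connected outside the $r$--neighborhood of $H$. We use it only through the following result.

\begin{prop}[{\cite[Proposition 6.6 and Theorem 6.7]{Tran}}]\label{tran}
If $G$ is one-ended and $H=\langle g\rangle$ is infinite cyclic and undistorted, then $div_g\preceq div(G,H)\preceq Div(G)$.
\end{prop}

\subsection{Hyperbolic graphs and cube complexes}

\begin{lem}\label{track}
For a hyperbolic graph there are $\kappa>0$ and $C$ with the following property. If $\gamma$ is a geodesic and $\alpha$ is a path with the same endpoints, then for each $t\geq0$ at most $C\abs{\alpha}e^{-\kappa t}$ vertices of $\gamma$ are at distance more than $t$ from $\alpha$.
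\end{lem}

\begin{proof}
Let $D$ be large compared with the hyperbolicity constant $\delta$. We may assume $t\geq2D$. Let $z\in\gamma$ be at distance more than $t$ from $\alpha$. Nearest point projection to $\gamma$ is coarsely Lipschitz. Hence $\alpha$ has a subpath $\alpha_z$ whose projection stays within $2D$ of $z$, and whose endpoints project to opposite sides of $z$ at distance at least $D$ from it. A geodesic between these endpoints passes within $D$ of $z$. By \cite[III.H.1.6]{BH} we get $t\leq D+1+\delta\log_2\abs{\alpha_z}$. Each edge of $\alpha$ lies in at most $4D+1$ of the paths $\alpha_z$, and the lemma follows.
\end{proof}

In a $\CAT(0)$ cube complex we use the path metric on the $1$--skeleton. A \emph{chain} is a sequence of disjoint hyperplanes in which each member separates its predecessor from its successor. It is \emph{tight} if no hyperplane separates two consecutive members; consecutive members then have intersecting carriers. Every chain refines to a tight one. In dimension $d$, a geodesic of length more than $dR$ crosses a tight chain of $R+1$ hyperplanes. An \emph{$R$--grid} is a pair of chains of $R+1$ hyperplanes such that each member of one crosses each member of the other. A finite-dimensional $\CAT(0)$ cube complex is hyperbolic if and only if it has no $R$--grid for some $R$ (see \cite{Gen}).

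\subsection{The $600$--cell}

We refer to \cite{Cox} for the $600$--cell. Its vertices are unit vectors in $\RR^4$. Adjacent vertices make an angle of $36^\circ$, and the next three angles that occur are $60^\circ$, $72^\circ$ and $90^\circ$. Its boundary is a flag complex with no induced $4$--cycle, and vertex links are icosahedra. The stabilizer of a tetrahedron is the symmetric group on its vertices and is generated by reflections. In any graph, $\st(i)$ denotes the set consisting of a vertex $i$ and its neighbors, and a \emph{square} is an induced $4$--cycle.

\begin{lem}\label{hemi}
For a vertex $i$ of the $600$--cell, let $E_i$ be the set of vertices $z$ with $\langle z,i\rangle\leq0$.
\begin{enumerate}
\item $E_i$ spans a connected graph, and $E_i\cap E_j\neq\varnothing$ if $j$ is adjacent to $i$.
\item A vertex lies in $E_i$ or has a neighbor in $E_i$ if and only if it is not in $\st(i)$.
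\item Each neighbor of $i$ has two non-adjacent neighbors outside $\st(i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Every vertex other than $-i$ has a neighbor at a larger angle from $i$, and $-i\in E_i\cap E_j$. This gives (1), and (2) for vertices at angle $72^\circ$ from $i$. Neighbors of $\st(i)$ are within $72^\circ$ of $i$. For a vertex $z$ at angle $60^\circ$ we may take $i=(1,0,0,0)$ and $z=\frac12(1,1,1,1)$. Then $z$ is adjacent to a vertex $\frac12(0,*,*,*)$ whose other entries are $1$, the golden ratio and its inverse. This proves (2). For (3), take the pentagon of vertices at distance two from $i$ in the link of the given neighbor.
\end{proof}

\section{Hadamard polyhedra}\label{poly}

In this section, we describe the Riemannian part of the construction. Everything rests on keeping the metric a product near every face.

\begin{defn}
A \emph{Hadamard polyhedron} is a complete, simply connected, smooth Riemannian manifold with corners $T$ of nonpositive sectional curvature, in which each point of a codimension $k$ stratum has a neighborhood isometric to $V\times[0,\epsilon)^k$ for some manifold $V$ without boundary.
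\end{defn}

Such a space is $\CAT(0)$ and its facets are convex. Hence each nonempty intersection of facets is a single convex face. The \emph{nerve} of $T$ is the simplicial complex $\Lambda$ whose vertices are the facets and whose simplices $\sigma$ correspond to the faces $F_\sigma$. We put $F_\varnothing=T$. Our polyhedra will have compact facets and cocompact isometry groups, so each $F_\sigma$ has a neighborhood $F_\sigma\times[0,\epsilon)^\sigma$ with uniform $\epsilon$. Products of Hadamard polyhedra are Hadamard polyhedra. Let $W_\Lambda$ be the right-angled Coxeter group of the $1$--skeleton of $\Lambda$.

\begin{prop}\label{reflect}
If $\Gamma$ acts properly and cocompactly by isometries on $T$, then $W_\Lambda\rtimes\Gamma$ acts properly and cocompactly by isometries on a Hadamard manifold of the same dimension. The nerve $\Lambda$ is a flag complex.
\end{prop}

\begin{proof}
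This is Davis's reflection trick. Glue copies of $T$ indexed by $W_\Lambda$ along their facets. The result is simply connected \cite[Theorem 9.1.3]{Dav}, and the product neighborhoods make the metric smooth. A clique of $\Lambda$ generates a finite group, which fixes a point. Point stabilizers in $W_\Lambda$ are conjugate to subgroups generated by simplices, so abelianizing shows that the clique is a simplex.
\end{proof}

\subsection{Truncation}

Nonpositively curved manifolds obtained by surgery in codimension two go back to Gromov and to Abresch--Schroeder \cite{AS}. The combinatorial operation below is the $2$--truncation of \cite{BV}.

\begin{lem}\label{trunc}
Let $\Gamma$ act on $T$ as above. Let $\mathcal E$ be an invariant set of edges of $\Lambda$, no two of which lie in a common simplex. Then $\Gamma$ acts properly and cocompactly on a Hadamard polyhedron whose nerve is obtained from $\Lambda$ by subdividing every edge in $\mathcal E$.
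\end{lem}

\begin{proof}
Remove $[0,1)^2$ from the quadrant $[0,\infty)^2$. Glue a long side of a $2\times1$ rectangle to the two exposed unit segments. We obtain a flat surface with three geodesic sides, two right-angled corners, and one cone point of angle $5\pi/2$. Near that point the metric is $ds^2+f(s)^2d\theta^2$ with $f(s)=5s/4$. For a small $\eta>0$, replace $f$ by a smooth convex function on $[-\eta,\infty)$ that equals $s+\eta$ near $-\eta$ and equals $5s/4$ for $s\geq1/2$. This gives a smooth nonpositively curved surface $\Sigma$ that is flat near its boundary and agrees with the quadrant outside a compact set.

The faces $F_e$ with $e\in\mathcal E$ are disjoint. In each neighborhood $F_e\times[0,\epsilon)^2$, replace the corner of the second factor by the corresponding part of a small rescaled copy of $\Sigma$. The metric is still a product near each face. The two facets in $e$ become disjoint, and a new facet meets both of them and all facets that met $F_e$.
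\end{proof}

Starting from a square, we obtain Hadamard polygons with any number $m\geq4$ of sides.

\begin{defn}\label{bary}
Let $U$ be a set of vertices of a flag complex $\Lambda$. The flag complex $\Lambda_U$ has the vertices of $\Lambda$, together with a new vertex $\hat\sigma$ for each simplex $\sigma$ of positive dimension that meets $U$. Put $[x]=\{x\}$ for an old vertex and $[\hat\sigma]=\sigma$. Distinct vertices $x,x'$ are adjacent if one of $[x],[x']$ contains the other, or if both are old vertices outside $U$ that are adjacent in $\Lambda$.
\end{defn}

\begin{cor}\label{barycor}
Suppose that $U$ is $\Gamma$--invariant and that adjacent vertices of $\Lambda$ lie in different orbits. Then $\Lambda_U$ is the nerve of a Hadamard polyhedron with a proper cocompact action of $\Gamma$.
\end{cor}

\begin{proof}
We adapt the usual factorization of barycentric subdivision into edge subdivisions \cite{LN}. Order the orbits of vertices, with those in $U$ first. A simplex of positive dimension that meets $U$ can be written $\sigma\cup\{x\}$, where $x$ is its last vertex and $\sigma$ meets $U$. Create its barycenter by subdividing the edge from $x$ to $\hat\sigma$, where $\hat\sigma=\sigma$ if $\sigma$ is a vertex. Do this in increasing order of $x$ and, for each orbit of $x$, in decreasing order of $\dim\sigma$. Edges treated at the same time lie in no common simplex, so Lemma~\ref{trunc} applies.

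By induction, the new vertex is adjacent when created to the vertices $y$ with $[y]\subset\sigma$, to $x$, to the barycenters of the larger simplices with last vertex $x$ that contain $\sigma$, and to the later old vertices that span a simplex with $\sigma\cup\{x\}$. Hence the final complex is $\Lambda_U$.
\end{proof}

\subsection{Attaching $120$--cells}

\begin{lem}\label{onetwenty}
There is a compact $4$--dimensional Hadamard polyhedron $\Omega$ whose nerve is the boundary of the $600$--cell, and on which all symmetries of the nerve act isometrically.
\end{lem}

\begin{proof}
We smooth the result of grafting along the facets, viewed as a convex hypersurface in Minkowski space as in \cite{Mes}. The right-angled hyperbolic $120$--cell is cut out of the hyperboloid in $\RR^{4,1}$ by a cone $\{u_z\geq0\}$. Here $u_z(x)=\langle x,e_z\rangle$, and the unit vectors $e_z$ of adjacent facets are orthogonal. Choose $\eta$ so small that $120\eta^2<1$ and, at each point of the cone with $1\leq-\langle x,x\rangle\leq2$, the facets with $u_z<2\eta$ are pairwise adjacent. Let $\chi$ be a smooth convex function equal to $\eta/2$ near $0$, with $\chi(u)=u$ for $u\geq\eta$. Let $\Omega$ be the subset of the cone on which
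\[-\langle x,x\rangle-\sum_z\bigl(\chi(u_z)^2-u_z^2\bigr)=1.\]
Near a point of $\Omega$, take orthonormal coordinates $(x_0,y,u)$, where $u$ lists the $u_z$ that are less than $2\eta$ at that point. The equation becomes
\[x_0=\Bigl(1+\abs{y}^2+\sum\chi(u_z)^2\Bigr)^{1/2}.\]
The right side is convex and its gradient has norm less than $1$. So $\Omega$ is spacelike, and the Gauss equation shows that its curvature is nonpositive. The right side does not depend on $u_z$ near $u_z=0$, which gives the product neighborhoods. Since $u\chi'(u)\leq\chi(u)$, the left side of the defining equation has positive radial derivative on $\Omega$. Thus radial projection identifies $\Omega$ with the $120$--cell.
\end{proof}

We next recall the subdivision of Przytycki--\'Swi\k{a}tkowski \cite{PS}. Fix a tetrahedron $\tau_0$ of the $600$--cell. For a vertex $z\notin\tau_0$, let $\car(z)$ be the nonempty set of vertices of $\tau_0$ that are not adjacent to $z$. For a face $\sigma$ of $\tau_0$, let $\sigma^*$ be the full subcomplex on the vertices $z\notin\tau_0$ with $\car(z)\subset\sigma$. Let $\Omega_\sigma$ be the intersection of the facets of $\Omega$ indexed by $\tau_0-\sigma$; its dimension is the number of vertices of $\sigma$. The reflections that permute $\tau_0-\sigma$ fix $\sigma^*$ and $\Omega_\sigma$ pointwise. So both objects are canonically defined for any simplex $\sigma$ with at most four vertices. For a $3$--dimensional complex $\Lambda$, let $\Lambda^*$ be the union of the $\sigma^*$. Each of its vertices $z$ has a \emph{carrier} $\car(z)$, which is a simplex of $\Lambda$.

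The next proposition is a smooth variant of strict hyperbolization \cite{CD}.

\begin{prop}\label{attach}
If $\Lambda$ is the nerve of a $4$--dimensional Hadamard polyhedron $T$ with a proper cocompact action of $\Gamma$, then so is $\Lambda^*$.
\end{prop}

\begin{proof}
Form the union $T^*$ of the pieces $F_\sigma\times\Omega_\sigma$, for all simplices $\sigma$ including $\varnothing$. For $\sigma'\subset\sigma$, the two pieces are glued along their common face $F_\sigma\times\Omega_{\sigma'}$. Near a generic point of this face, the pieces indexed by the simplices between $\sigma'$ and $\sigma$ form the orthants of $F_\sigma\times\Omega_{\sigma'}\times(-\epsilon,\epsilon)^{\sigma-\sigma'}$. The same description holds where $\Omega_{\sigma'}$ meets a facet not indexed by $\tau_0$. Hence the metric is smooth, nonpositively curved and a product near each face. The space $T^*$ deformation retracts to $T$.

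The facet $z\notin\tau_0$ of $\Omega$ meets $\Omega_\sigma$ exactly when $\car(z)\subset\sigma$. The products of these intersections with $F_\sigma$, over all $\sigma\supset\car(z)$, form one facet of $T^*$. These are all the facets, and their nerve is $\Lambda^*$.
\end{proof}

Statement (3) of the next lemma is due to \cite{PS}.

\begin{lem}\label{ps}
The following hold in $\Lambda^*$.
\begin{enumerate}
\item Adjacent vertices have nested carriers.
\item If $z$ has non-adjacent neighbors $p$ and $q$, then $\car(z)\subset\car(p)\cup\car(q)$.
\item There is no square.
\end{enumerate}
\end{lem}

\begin{proof}
If $z,z'$ are adjacent, $i\in\car(z)-\car(z')$ and $j\in\car(z')-\car(z)$, then $z,z',i,j$ is a square in the $600$--cell. This proves (1). In (2) we may therefore assume that $\car(z)$ contains $\car(p)$ and $\car(q)$. Any other vertex $i$ of $\car(z)$ would give the square $z,p,i,q$.

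Let $z,p,z',q$ be a square in which $\car(z)$ has the largest dimension. Then $\car(z)=\car(p)\cup\car(q)$. By (1), $\car(z')$ either lies in $\car(p)$ or $\car(q)$, or contains both. In either case the square lies in a single $\sigma^*$, which is impossible.
\end{proof}

\section{Construction of the manifolds}\label{constr}

In this section, we associate a closed $4$--manifold to each of the following triples $(Q,c,\Delta)$.
\begin{itemize}
\item[(I)] $Q=\ZZ^{k+1}\rtimes\ZZ$ with $k\geq1$, where $\ZZ$ acts by a single unipotent Jordan block; $c$ generates the center; $\Delta(t)=t^{k+1}$.
\item[(II)] $Q=\langle c,s\mid scs^{-1}=c^2\rangle$ and $\Delta(t)=e^t-1$.
\end{itemize}
In both cases $Q$ is residually finite and $\Delta$ is superadditive. The length of $c^m$ is comparable to $\Delta^{-1}(\abs m)$ (see \cite{Osi} for (I)). Moreover, $Q$ has linear filling length: a trivial word of length $n$ can be reduced to the empty word, by applying relators and free reductions and expansions, through words of length at most $Cn$. For nilpotent groups this is proved in \cite{GHR}. The group in (II) is asynchronously automatic \cite{ECH}, and such groups have linear filling length (see \cite{Ril}).

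\subsection{A Rips complex}

A square complex is \emph{VH} if its edges are divided into horizontal and vertical ones, and these alternate around each square. The following version of the Rips construction \cite{Rip} follows Wise \cite{Wis} and Haglund--Wise \cite{HW}.

\begin{lem}\label{rips}
There are a compact nonpositively curved VH complex $Y_0$, an epimorphism $\pi\colon\Gamma_0=\pi_1Y_0\to Q$ and an embedded horizontal circle $\beta$ such that:
\begin{enumerate}
\item $\beta$ maps to $c$, and is a geodesic for a locally $\CAT(-1)$ metric on $Y_0$;
\item $N=\ker\pi$ is finitely generated and at most exponentially distorted.
\end{enumerate}
\end{lem}

\begin{proof}
Take a finite presentation of $Q$ with reduced relators and with $c$ in the generating set $I$. Let $\ell\geq5$ exceed the length of each relator by at least $2$. The horizontal letters are those of $I$ and new letters $a_1,\dots,a_n$. The vertical letters are new letters $e_1,\dots,e_n$. Each relator of $\Gamma_0$ has the form $w_1ew_2e'w_3e''$, where the $w_i$ are reduced horizontal words of length $\ell$ and $e,e',e''$ are vertical letters. We take:
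\begin{itemize}
\item for each $x\in I^{\pm1}$ and each $j$, a relator containing $xe_jx^{-1}$;
\item for each $x\in I^{\pm1}$ and each $j$, a relator with $xa_jx^{-1}$ in the interior of $w_1$;
\item for each relator of $Q$, a relator with that word in the interior of $w_1$.
\end{itemize}
All other horizontal letters in these relators are positive letters $a_i$. Each of the other vertical letters sits in a cyclic subword $a_ie_ja_i$, with a different pair $(i,j)$ each time. There are $O(n)$ relators, so this is possible for large $n$. The subgroup $N$ generated by the $a_i$ and $e_j$ is normal, with quotient $Q$.

Let $Y_0$ be the presentation complex and $\beta$ the loop $c$. Make each $2$--cell a regular right-angled hyperbolic hexagon with sides $w_1,e,w_2,e',w_3,e''$. The link of the vertex has edges of length $\pi/2$ between horizontal and vertical ends, no two with the same endpoints. Its other edges have length $\pi$ and join distinct horizontal ends. So every cycle has length at least $2\pi$, and distinct horizontal ends are at distance at least $\pi$. This proves (1). Bisect each letter, cut each hexagon into six $\ell\times1$ rectangles meeting at its center, and tile them by unit squares. The links are simple bipartite graphs, so we obtain a nonpositively curved VH complex.

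Since the filling length of $Q$ is linear, an element of $N$ of length $m$ in $\Gamma_0$ is a product of at most $e^{Cm}$ conjugates, by words of length at most $Cm$, of elements of a fixed finite subset of $N$. Conjugation by a generator multiplies length in $N$ by at most a constant. This proves (2).
\end{proof}

Join two copies of $Y_0$ by an annulus $\beta\times[0,1]$. We obtain a nonpositively curved VH complex $Y_1$, with universal cover $\tY$. Extend $\pi$ to $\pi_1Y_1$ by folding the two copies together. Collapsing the annulus gives a locally $\CAT(-1)$ complex, so $\pi_1Y_1$ is torsion-free and hyperbolic.

The lifts of $\beta\times\{1/2\}$ are hyperplanes of $\tY$, which we call \emph{seams}. They cut $\tY$ into \emph{blocks}. The carriers of distinct seams are disjoint. Only finitely many hyperplanes cross two given seams, since these correspond to distinct periodic geodesics of a $\CAT(-1)$ space.

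\subsection{Thickening}

\begin{prop}\label{thick}
Some finite index subgroup $\Gamma$ of $\pi_1Y_1$ acts freely and cocompactly on a $4$--dimensional Hadamard polyhedron $T$ with the following structure. It is divided into compact chambers, indexed equivariantly by the vertices of $\tY$, by totally geodesic walls indexed by the hyperplanes of $\tY$. For each facet $x$ of $T$, the chambers that meet $x$ correspond to the vertices of a single cube $\cell(x)$ of $\tY$.
\end{prop}

\begin{proof}
By Agol \cite{Ago} and Haglund--Wise \cite[Proposition 3.10]{HW}, $Y_1$ has a finite cover $Y$ whose hyperplanes are embedded and neither self-osculate, directly or indirectly, nor inter-osculate. Let $\Gamma=\pi_1Y$, and label each edge by its hyperplane in $Y$. Let $K$ be the crossing graph of these hyperplanes; it is bipartite, with parts $K_1$ and $K_2$. The edges at a vertex $p$ have distinct labels, forming a set $K_p$. Two of them span a square exactly when their labels are adjacent in $K$.

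Take a product of two Hadamard polygons, and identify $K_i$ with a set of pairwise disjoint sides of the $i$th polygon. Using Lemma~\ref{trunc}, subdivide the edges of the nerve between $K_1$ and $K_2$ that are not edges of $K$. Now $K$ is a full subcomplex. Next, for each vertex $s$ of $K_1$ in turn and then for each vertex $s$ of $K_2$, subdivide one after another the edges that join $s$ to vertices outside $K$ when its turn begins. Call the resulting polyhedron $P$.

The neighbors in $K$ of any vertex outside $K$ now form a clique. Indeed, a vertex created for $s$ has no other neighbor in the part containing $s$, and these vertices replace all former neighbors of $s$ outside $K$. So after the first pass each vertex outside $K$ has at most one neighbor in $K_1$. The second pass preserves this and does the same for $K_2$. If a vertex created for $s\in K_2$ has a neighbor in $K_1$, that neighbor is adjacent to $s$.

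For a vertex $p$ of $\tY$, obtain the chamber $P_p$ from $P$ by subdividing the edges of $K$ that have exactly one endpoint in $K_p$. No two edges of $K$ lie in a common simplex, so we can use the same rescaled surface $\Sigma$ for all these truncations. In $P_p$, the neighbors in $K_p$ of any facet outside $K_p$ form a clique.

If an edge labeled $s$ joins $p$ to $p'$, then $s$ has the same neighbors in $K_p$ as in $K_{p'}$. Hence the facets $s$ of $P_p$ and $P_{p'}$ are identical, and we glue them. Four chambers meet around a codimension two face for each square of $\tY$. The union $T$ is thus smooth, with product neighborhoods of its faces, and it is homotopy equivalent to $\tY$. A facet of $P_p$ outside $K_p$ continues across exactly those glued facets that it meets. They span a cube at $p$, and the facet closes up over that cube.
\end{proof}

Let $\Lambda_0$ be the nerve of $T$. The faces of $T$ are compact discs, so $\Lambda_0$ is the dual triangulation of $\partial T$. Each tetrahedron of $\Lambda_0$ is a corner of a unique chamber, and so belongs to a block. Let $A$ be the full subcomplex of $\Lambda_0$ on the facets whose cell crosses a seam. Its simplices are the faces that meet the walls of the seams. Placing the barycenters of these faces on those walls, we identify $A$ with the union of the boundaries of those walls. In particular, $A$ is a surface, and every tetrahedron has a vertex outside $A$. A \emph{gallery} is a sequence of tetrahedra in which consecutive ones share a triangle.

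\begin{lem}\label{gallery}
Two tetrahedra in the same block are joined by a gallery that crosses no triangle of $A$.
\end{lem}

\begin{proof}
Cut $T$ along the walls of the seams. The piece $T_S$ of a block $S$ is a contractible $4$--manifold, with a free cocompact action of a group of cohomological dimension at most $2$. Hence $H_1(T_S,\partial T_S)\cong H^3_c(T_S)=0$, and $\partial T_S$ is connected. The wall of a seam is a contractible $3$--manifold with a cocompact action of $\ZZ$, so its boundary is connected for the same reason. Removing these walls from $\partial T_S$ therefore leaves a connected manifold, which is a component of $\partial T-A$. A generic path in it gives the gallery.
\end{proof}

For a block $S$, let $\Gamma_S$ be its stabilizer in $\Gamma$ and put $N_S=\Gamma_S\cap\ker\pi$. These groups have finite index in conjugates of a copy of $\Gamma_0$ and of $N$. So $N_S$ is finitely generated and at most exponentially distorted in $\Gamma_S$.

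Given a set of triangles of $\Lambda_0$, called \emph{doors}, a \emph{room} is an equivalence class of tetrahedra under galleries that cross only doors.

\begin{lem}\label{doors}
After replacing $\Gamma$ by a finite index subgroup, there is a $\Gamma$--invariant set of doors, none of them in $A$, such that:
\begin{enumerate}
\item each block $S$ contains an $N_S$--invariant room;
\item there is a $\pi$--equivariant map $\varphi$ from the set of rooms to $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
For one block $S$ in each orbit, use Lemma~\ref{gallery} to choose a connected, $N_S$--invariant, $N_S$--cocompact subgraph $\mathcal C_S$ of the dual graph of $\Lambda_0$, lying in $S$ and crossing no triangle of $A$. The elements $\gamma\in\Gamma$ for which $\gamma\mathcal C_S$ meets $\mathcal C_S$ form finitely many cosets of $N_S$, so they have finitely many images in $Q$. Choose a finite index normal subgroup $Q'$ of $Q$ that contains none of the nontrivial images. Replace $\Gamma$ by $\Gamma\cap\pi^{-1}(Q')$; this does not change $N_S$.

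For one block in each of the new orbits, choose a translate of one of the $\mathcal C_S$ lying in it. Let the doors be the triangles dual to edges of the $\Gamma$--translates of these graphs. Two such translates are equal or disjoint. Each room is one of them or a single tetrahedron, so its stabilizer lies in $\ker\pi$. Both statements follow.
\end{proof}

\subsection{The manifold}

Let $\Lambda_1=\Lambda_0^*$, and let $B$ be the set of its vertices $z$ with $\car(z)\subset A$. For a tetrahedron $\tau$ of $\Lambda_0$, identify $\tau$ with $\tau_0$ and put
\[U_\tau=\bigcup_{i\in\tau-A}E_i,\qquad S_\tau=\{\,z\in\tau^*\mid z\notin B\,\}.\]
By Lemma~\ref{hemi}, the set $U_\tau$ is connected, its vertices have carrier $\tau$, and $S_\tau$ consists of $U_\tau$ and its neighbors.

For each door $\theta$ choose, equivariantly, a vertex $i\in\theta-A$. The complex $\theta^*$ is obtained from an icosahedron by deleting the triangle $\theta$. Let $u_\theta$ be the vertex of this icosahedron opposite to $i$. Its carrier is $\theta$, and the carriers of all its neighbors in $\Lambda_1$ contain $i$. By Lemma~\ref{hemi}(2), it has a neighbor in $U_\tau$ for both tetrahedra $\tau\supset\theta$.

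Let $U$ be the union of all the sets $U_\tau$ and all the vertices $u_\theta$. Lemma~\ref{ps}(1) and the preceding remarks give:
\begin{itemize}
\item[(U1)] the components of the graph spanned by $U$ correspond to the rooms;
\item[(U2)] $\st(u)\cap B=\varnothing$ for every $u\in U$.
\end{itemize}

The group $\Gamma$ acts freely on the simplices of $\Lambda_0$. So adjacent vertices of $\Lambda_1$, having nested carriers, lie in different orbits. The same then holds for
\[\Lambda=(\Lambda_1)_U.\]
By Proposition~\ref{attach}, Corollary~\ref{barycor} and Proposition~\ref{reflect}, the group
\[G=W\rtimes\Gamma,\qquad W=W_\Lambda,\]
acts properly and cocompactly on a $4$--dimensional Hadamard manifold. Map $G$ to an elementary abelian $2$--group by killing $\Gamma$ and sending each vertex of $\Lambda$ to a basis element indexed by its orbit. Every finite subgroup of $G$ is conjugate into the group generated by a clique, so the kernel is torsion-free. It also contains $\Gamma$. We let $M$ be the quotient of the Hadamard manifold by this kernel. It is a closed Riemannian $4$--manifold of nonpositive curvature, and $\pi_1M$ has finite index in $G$.

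\section{Squares and grids}\label{squares}

In this section, we build a cube complex for $G$ and show that each large grid in it belongs to a room.

For a vertex $z$ of $\Lambda_1$, let $\cell(z)$ be the intersection of the cubes $\cell(x)$ with $x\in\car(z)$. It is a nonempty cube. By Lemma~\ref{ps}(1), the cells of adjacent vertices are nested. For a new vertex $\hat\sigma$ of $\Lambda$, let $\cell(\hat\sigma)$ be the smallest of the cells of the vertices of $\sigma$. The cells of adjacent vertices of $\Lambda$ are again nested.

Let $\Lambda^+$ be the graph obtained from the $1$--skeleton of $\Lambda$ by adding the hyperplanes of $\tY$ as \emph{inner} vertices. Two inner vertices are adjacent if they cross. An inner vertex is adjacent to $z\in\Lambda$ if it crosses $\cell(z)$. Define $\Lambda_1^+$ in the same way, and put $[y]=\{y\}$ for inner $y$. Since cells are cubes, every common neighbor of two non-adjacent inner vertices is inner.

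\begin{defn}
The cube complex $X$ has vertex set $W\times\tY^{(0)}$. Let $w\in W$, let $D$ be a cube of $\tY$, and let $\sigma$ be a possibly empty clique of $\Lambda$ with $D\subset\cell(z)$ for all $z\in\sigma$. Then $w\langle\sigma\rangle\times D^{(0)}$ spans a cube of $X$.
\end{defn}

The group $G$ acts properly and cocompactly on $X$ by $(w,\gamma)(w',p)=(w\,\gamma(w'),\gamma p)$. The projection from $X$ to the Davis complex of $W$ has contractible fibers over the open cubes, so $X$ is contractible. Its links are flag complexes, so $X$ is $\CAT(0)$. Let $d=\dim X$.

Each edge of $X$, and hence each hyperplane, has a \emph{type} in $\Lambda^+$. Distinct edges at a vertex have distinct types, and they span a square exactly when their types are adjacent. Thus crossing hyperplanes have adjacent types, while consecutive members of a tight chain have distinct non-adjacent types.

\begin{lem}\label{nosquare}
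If two distinct non-adjacent vertices of $\Lambda_1^+$ are not both inner, then their common neighbors form a clique.
\end{lem}

\begin{proof}
We must show that every square consists of inner vertices. A square has an inner vertex by Lemma~\ref{ps}(3). If two opposite vertices are inner, then all four are. An inner vertex $y$ is adjacent to $z\in\Lambda_1$ exactly when it crosses $\cell(x)$ for every $x\in\car(z)$. So Lemma~\ref{ps}(2) excludes a square with exactly one inner vertex. Finally, suppose $y,y',p,q$ is a square in which only $y$ and $y'$ are inner. By symmetry and Lemma~\ref{ps}(1) we may assume $\car(p)\subset\car(q)$. Then $y$ is adjacent to $p$, a contradiction.
\end{proof}

A \emph{diagonal} is a pair of opposite vertices, not both inner, of a square in $\Lambda^+$. The other pair is then a diagonal too. We say that $u\in U$ \emph{supports} a vertex $x$ of $\Lambda^+$ if $[x]\subset\st(u)$, the star being taken in $\Lambda_1^+$. By (U2), supported vertices are not in $B$.

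\begin{lem}\label{diag}
Let $\{p,q\}$ be a diagonal.
\begin{enumerate}
\item Some $u\in U$ supports $p$, $q$ and all their common neighbors.
\item All vertices of $U$ that support both $p$ and $q$ belong to the same room.
\end{enumerate}
\end{lem}

\begin{proof}
We use two consequences of Definition~\ref{bary}. If $x$ and $x'$ are adjacent in $\Lambda^+$, then $[x]\cup[x']$ is a clique of $\Lambda_1^+$. If $x\neq x'$ are not adjacent but $[x]\cup[x']$ is a clique, then this clique meets $U$.

Suppose first that $[p]\cup[q]$ is a clique. It contains some $u\in U$, and this $u$ satisfies (1). Any vertex supporting $p$ and $q$ lies in $\st(u)$, so (2) follows from (U1).

Otherwise choose distinct non-adjacent vertices $p_0\in[p]$ and $q_0\in[q]$. Their common neighbors form a clique $\omega$ by Lemma~\ref{nosquare}. Every common neighbor $x$ of $p$ and $q$ has $[x]\subset\omega$. For the opposite diagonal $\{p',q'\}$, the set $[p']\cup[q']\subset\omega$ is therefore a clique, and so contains some $u\in U$. This $u$ satisfies (1). Any vertex supporting $p$ and $q$ lies in $\omega$, which gives (2).
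\end{proof}

Thus each diagonal has a well-defined room, and the two diagonals of a square have the same room. Fix $R\geq2$ such that $\tY$ has no $R$--grid.

\begin{lem}\label{grid}
If two tight chains form an $R$--grid in $X$, then the types of any two consecutive members of either chain form a diagonal.
\end{lem}

\begin{proof}
Consecutive pairs from the two chains give a square in $\Lambda^+$. Suppose that one pair has inner types. Then every hyperplane crossing both of its members is inner, so the other chain is inner. By the same argument the first chain is inner, as is every hyperplane that separates two members of either chain. Each chain is therefore crossed by a geodesic in a single copy of $\tY$, and its types form a chain in $\tY$. These two chains form an $R$--grid in $\tY$, a contradiction.
\end{proof}

\section{The upper bound}\label{upper}

In this section, we work in a Cayley graph of $G$. Put $F(n)=n^3/(\log n)^k$ in case (I). In case (II), put $F(n)=n^{3-\epsilon}$, with $\epsilon\in(0,1/2)$ to be chosen. Abelian subgroups of $G$ are undistorted, since $G$ is a $\CAT(0)$ group \cite{BH}.

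\begin{defn}
A \emph{ray} is a sequence $(ga^n)_{n\geq0}$ with $a$ of infinite order. Let $f$ be one of the functions $n$, $n^2$, $F(n)$. Two rays are \emph{$f$--close} if there is $C$ such that, for all large $n$, their $n$th terms are joined by a path of length at most $Cf(n)$ outside $B(1,n/C)$.
\end{defn}

This is an equivalence relation, and it is preserved by left translation. The next lemma is the comb argument used in \cite{Mac,BD,BT1}.

\begin{lem}\label{comb}
Let $\ray=(a^n)$ be $n$--close to $(a^{-n})$. Let $J\subset G$ be finite and symmetric, and suppose that $s\ray$ is $f_s$--close to $\ray$ for each $s\in J$. For each $L$ there is $C$ such that the following holds for large $n$. Suppose that $x=s_1\cdots s_m$ with $s_i\in J$, that $\abs x\geq n/L$, and that every prefix $s_1\cdots s_i$ has length at most $Ln$ in $G$. Then $x$ is joined to $a^n$ outside $B(1,n/C)$ by a path of length at most $C\bigl(n+\sum_if_{s_i}(n)\bigr)$.
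\end{lem}

\begin{proof}
Since $x\langle a\rangle$ is a uniform quasigeodesic, one of its two halves starting at $x$ avoids $B(1,n/C)$. Follow that half to $xa^{\pm Dn}$, where $D$ is a large constant. If necessary, pass to $xa^{Dn}$ by a path of linear length. Then join $s_1\cdots s_ia^{Dn}$ to $s_1\cdots s_{i-1}a^{Dn}$, for $i=m,\dots,1$, by translates of the given paths. Each translate avoids a ball of radius comparable to $Dn$ centered within $Ln$ of the identity. So for large $D$ it avoids $B(1,n)$. Finally return from $a^{Dn}$ to $a^n$ along $\ray$.
\end{proof}

For each tetrahedron $\tau$ of $\Lambda_0$ choose, equivariantly, a vertex $u\in U_\tau$ and a neighbor $x$ of $u$ in $\Lambda_1$. They are not adjacent in $\Lambda$. Let $\ray_\tau$ be the ray $\bigl((ux)^n\bigr)$. For $\gamma\in\Gamma$, the ray $\gamma\ray_\tau$ stays at bounded distance from $\ray_{\gamma\tau}$.

\begin{lem}\label{hubs}
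\
\begin{enumerate}
\item The rays $\ray_\tau$ of the tetrahedra in one room, and their reverses, are all $n$--close.
\item For each vertex $z$ of $\Lambda$ there is $\tau$ such that $z\ray_\tau$ is $n^2$--close to $\ray_\tau$.
\item The rays $\ray_\tau$ of the tetrahedra in one block are all $n^2$--close.
\end{enumerate}
\end{lem}

\begin{proof}
Let $ux$ be an edge of $\Lambda_1$ with $u\in U$. Take a triangle containing it, and let $\sigma,\sigma'$ be the two tetrahedra of $\Lambda_1$ on that triangle. Then $u,\hat\sigma,x,\hat\sigma'$ is a square in $\Lambda$. So the elements $ux$ and $\hat\sigma\hat\sigma'$ generate $\ZZ^2$, and the four rays they define are $n$--close. The link of $u$ in $\Lambda_1$ is connected. Hence the rays of all edges at $u$ are $n$--close, and (1) follows from (U1).

Suppose that $z$ equals $u$ or $x$, or that $z=\hat\sigma$ with $u,x\in\sigma$. Then $z$ inverts or centralizes $ux$. So $z\ray_\tau$ is $n$--close to $\ray_\tau$ for any $\tau$ in the room of $u$. This proves (2) for $z\notin B$. It also shows that $z\ray_\tau$ is $n$--close to $\ray_\tau$ whenever $z\in S_\tau$. By Lemma~\ref{comb},
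\begin{equation}\label{pq}
\bigl((pq)^n\bigr)\text{ is $n^2$--close to $\ray_\tau$ whenever $p,q\in S_\tau$ are distinct and non-adjacent.}
\end{equation}

Let $z\in B$. Choose $\tau\supset\car(z)$ and $i\in\tau-A$. Then $z$ is adjacent to $i$ in the $600$--cell, so by Lemma~\ref{hemi}(3) it has non-adjacent neighbors $p,q\in S_\tau$. By (U2) they are still its neighbors in $\Lambda$. So $z$ centralizes $pq$, and (2) follows from \eqref{pq}.

Let $\tau,\tau'$ share a triangle $\theta$ that has a vertex $i\notin A$. The pentagon of vertices at distance two from $i$ in the icosahedron of $\theta$ lies in $S_\tau\cap S_{\tau'}$. By \eqref{pq}, the rays $\ray_\tau$ and $\ray_{\tau'}$ are $n^2$--close. Now (3) follows from Lemma~\ref{gallery}.
\end{proof}

\begin{lem}\label{saving}
Let $b$ generate the stabilizer in $\Gamma$ of a seam, and let $S$ be either adjacent block. If $\epsilon$ is small, then $(b^n)$ is $F$--close to $\ray_\tau$ for the tetrahedra $\tau$ in $S$.
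\end{lem}

\begin{proof}
We may take $\tau$ in the $N_S$--invariant room. By Lemma~\ref{hubs}, generators of $N_S$ move $\ray_\tau$ to $n$--close rays, and generators of $\Gamma_S$ move it to $n^2$--close rays.

Put $t=\eta\log n$ for a small constant $\eta$, and put $m=\lfloor\Delta(t)\rfloor$. The element $\pi(b)$ is conjugate to a power of $c$, and $\pi(\Gamma_S)$ has finite index in $Q$. So for $0\leq j\leq m$ there is $v_j\in\Gamma_S$ of length at most $Ct$ with $\pi(v_j)=\pi(b^j)$; take $v_0=1$. The element $\nu_j=v_jbv_{j+1}^{-1}$ lies in $N_S$, where it has length at most $e^{Ct}$. We have
\[b^j=\nu_0\nu_1\cdots\nu_{j-1}v_j.\]
Choose $\eta$ so that $m$ and $e^{Ct}$ are at most $\sqrt n$. Cutting $b^n$ into powers of exponent at most $m$, we write it using at most $ne^{Ct}$ generators of $N_S$ and at most $Cnt/m$ generators of $\Gamma_S$. All prefixes have length at most $Cn$. Lemma~\ref{comb} gives a path of length at most
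\[C\bigl(n^2e^{Ct}+n^3t/\Delta(t)\bigr).\]
This is at most $CF(n)$ in case (I), and also in case (II) if $\epsilon<\eta$. There are finitely many orbits of seams, so one $\epsilon$ serves for all of them.
\end{proof}

\begin{prop}\label{up}
$Div(G)\preceq rF(r)$.
\end{prop}

\begin{proof}
By Lemma~\ref{saving}, the rays of adjacent blocks are $F$--close. So all the rays $\ray_\tau$ are $F$--close to a fixed one, say $\ray=(a^n)$. By Lemma~\ref{hubs}(2), the ray $s\ray$ is $F$--close to $\ray$ for every vertex $s$ of $\Lambda$. The same holds for every $s\in\Gamma$, hence for all $s$ in a finite generating set of $G$. Apply Lemma~\ref{comb} to geodesic words. Each element of length $r$ is joined to $a^r$ outside $B(1,r/C)$ by a path of length at most $CrF(r)$.
\end{proof}

\section{The lower bound}\label{lower}

In this section, we work in $X$. Choose $g\in\Gamma$ that translates along a line in the tree dual to the seams. Let $\seam_0$ be a seam on that line and put $\seam_i=g^i\seam_0$. Let $B_i\subset B$ be the set of vertices of $\Lambda$ whose cell crosses $\seam_i$. These sets are disjoint. The hyperplane of type $\seam_i$ that meets $\{1\}\times\tY$ has carrier $H_i$, whose vertices are the pairs $(w,p)$ with $w\in\langle B_i\rangle$ and $p$ in the carrier of $\seam_i$. These hyperplanes form a chain. Fix a vertex $o$ of $H_0\cap(\{1\}\times\tY)$.

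\subsection{Two projections}

Let $X_0$ be the convex subcomplex of $X$ on the vertices $\langle B_0\rangle\times\tY^{(0)}$. Killing the generators of $W$ outside $B_0$ gives a $1$--Lipschitz retraction $f\colon X^{(0)}\to X_0^{(0)}$.

\begin{lem}\label{xzero}
\
\begin{enumerate}
\item $X_0$ is hyperbolic, and $f(H_1)$ has bounded projection to $H_0$.
\item Suppose that every hyperplane separating the vertices $x$ and $x'$ crosses all members of a tight chain of $R+1$ hyperplanes. Then $d(f(x),f(x'))\leq dR$.
\end{enumerate}
\end{lem}

\begin{proof}
An $R$--grid in $X_0$ would give, by Lemma~\ref{grid}, a diagonal with a vertex in $B_0$. This contradicts Lemma~\ref{diag}(1). The set $f(H_1)$ is the carrier of $\seam_1$ in $\{1\}\times\tY$, and only finitely many hyperplanes cross both it and $H_0$. This proves (1).

In (2) we may assume $d(x,x')>dR$. Then the given chain is half of an $R$--grid of tight chains. So the types of two of its members form a diagonal, which has a vertex $z\in\Lambda$. The hyperplanes separating $x$ from $x'$ have no type in $B$, by Lemma~\ref{diag}(1), and their inner types cross $\cell(z)$. Hence $f(x)$ and $f(x')$ have the same first coordinate, and their second coordinates are at distance at most $2$.
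\end{proof}

Choose a $\pi$--equivariant map $\psi\colon\tY^{(0)}\to Q$; it is Lipschitz. Let $Z$ be the graph on $\langle B_0\rangle\times Q$ with two kinds of edges. We join $(w,q)$ to $(w,qs)$ for each generator $s$ of $Q$. We also join $(w,q)$ to $(wz,q)$ when $z\in B_0$ and $q$ is the image under $\psi$ of a vertex of $\cell(z)$. The map $\zeta(w,p)=(w,\psi(p))$ from $X_0^{(0)}$ to $Z$ is Lipschitz.

\begin{lem}\label{distort}
If $x,x'\in H_0$ and $d_Z(\zeta(x),\zeta(x'))\leq t$ with $t\geq1$, then $d(x,x')\leq C\Delta(Ct)$.
\end{lem}

\begin{proof}
Let a path of length at most $t$ in $Z$ use the letters $z_1,\dots,z_m$ of $B_0$, at the points $\psi(p_j)$ with $p_j\in\cell(z_j)$. Let $p_0$ and $p_{m+1}$ be the second coordinates of $x$ and $x'$. All $p_j$ lie in the carrier of $\seam_0$. A cyclic group acts cocompactly on this carrier, and its generator maps to a conjugate of a nonzero power of $c$. Hence $d(p_j,p_{j+1})\leq C\Delta(Ct_j+C)$, where $t_j=d_Q(\psi(p_j),\psi(p_{j+1}))$. Walk from $x$ through the points $p_j$, applying $z_j$ at $p_j$. This path ends at $x'$. Since $m+\sum t_j\leq t$ and $\Delta$ is superadditive, its length is at most $C\Delta(Ct)$.
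\end{proof}

\subsection{Covers by half-spaces}

For a hyperplane $h$ of $X$, let $h^+$ be its half-space not containing $o$. Write $h'\leq h$ if $h'^+\supset h^+$. Two hyperplanes whose half-spaces meet are comparable or cross. The \emph{level} of $h$ is the largest number of terms in a chain $h_1<h_2<\dots<h$; these are the layers of the normal cube paths of \cite{NR}. A vertex lies in at most $d$ half-spaces of each level. Each hyperplane of level $j>1$ lies above one of level $j-1$, and the two form a tight chain.

Let $y(h)$ be the vertex of $h^+$ closest to $o$. It is separated from $o$ by exactly the hyperplanes $h'\leq h$. If $h'<h$ have consecutive levels, then the neighbor of $y(h)$ across $h$ lies in the carriers of both $h$ and $h'$. Indeed, a hyperplane separating it from the carrier of $h'$ would lie strictly between them.

Fix a large integer $r$ and a path $\alpha$ from $x\in H_0$ to $x'\in H_1$ that avoids $B(o,dr)$. Each vertex of $\alpha$ lies in a half-space of level $j$, for every $j\leq r$.

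\begin{defn}
A \emph{$j$--cover} is a sequence $h_1,\dots,h_m$ of hyperplanes of level $j$ with $x\in h_1^+$, $x'\in h_m^+$ and $h_i^+\cap h_{i+1}^+\neq\varnothing$ for all $i<m$. Let $m_j$ be the least number of terms in a $j$--cover.
\end{defn}

\begin{lem}\label{covers}
We have $m_1\leq m_2\leq\dots\leq m_r$ and $\abs\alpha\geq\sum_{j\leq r}(m_j-1)$.
\end{lem}

\begin{proof}
Replacing each term of a cover by a hyperplane below it gives the first statement. For the second, choose a half-space of level $j$ containing $x$ and follow $\alpha$. Whenever an edge leaves the current half-space, choose a new one of level $j$ containing its endpoint. The new half-space contains the whole edge, so we obtain a $j$--cover. Hence at least $m_j-1$ edges of $\alpha$ are dual to hyperplanes of level $j$.
\end{proof}

Now fix $j\leq r-R$ and a shortest $(j+R)$--cover $h_1,\dots,h_m$. Put $y_i=y(h_i)$. Call an index $i<m$ a \emph{merger} if some hyperplane of level $j$ lies below both $h_i$ and $h_{i+1}$. At least half of the mergers can be chosen with disjoint pairs $\{i,i+1\}$. Replacing each of these pairs by one hyperplane shortens the cover, so
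\begin{equation}\label{mergers}
m_{j+R}-m_j\geq\tfrac12\,\#\{\text{mergers}\}.
\end{equation}

\begin{lem}\label{runs}
There is $C$, independent of $\alpha$, $r$ and $j$, such that:
\begin{enumerate}
\item $d(f(y_i),f(y_{i+1}))\leq C$ for all $i<m$;
\item if $i<i'$ and there are $s$ mergers in $[i,i')$, then $d_Z(\zeta f(y_i),\zeta f(y_{i'}))\leq C(s+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $i$ choose a tight chain $\mathfrak c_i$ with levels $j,\dots,j+R$ that ends at $h_i$. Let $h$ separate $y_i$ from $y_{i+1}$; say $h\leq h_i$ and $h\not\leq h_{i+1}$. For $h'\in\mathfrak c_{i+1}$, the half-spaces $h^+$ and $h'^+$ meet, and $h\not\leq h'$. Therefore
\begin{equation}\label{dich}
\text{either $h$ crosses $h'$, or $h'<h$.}
\end{equation}
The second case is impossible if $h$ has level less than $j$.

Walk from $y_i$ to the median of $o,y_i,y_{i+1}$, crossing hyperplanes in order of decreasing level. After at most $d(R+1)$ steps, all remaining hyperplanes cross every member of $\mathfrak c_{i+1}$. Lemma~\ref{xzero}(2) bounds the distance moved under $f$. The same applies to $y_{i+1}$, and (1) follows.

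Suppose that $i$ is not a merger. Then no hyperplane of level at least $j$ lies below both $h_i$ and $h_{i+1}$. So $\mathfrak c_i$ and $\mathfrak c_{i+1}$ form an $R$--grid, and the second case of \eqref{dich} never occurs. By Lemma~\ref{grid}, the types of the last two members of $\mathfrak c_i$ form a diagonal $D_i$. It is opposite to $D_{i+1}$ in a square, so the two have the same room. Every hyperplane separating $y_i$ from $y_{i+1}$ has a type adjacent to both vertices of $D_i$ or of $D_{i+1}$. This type is not in $B$, so $f(y_i)$ and $f(y_{i+1})$ have the same first coordinate.

Thus along a run of indices without mergers, both the first coordinate of $f(y_i)$ and the room of $D_i$ are constant. The diagonal $D_i$ has a vertex $z\in\Lambda$, supported by some $u\in U$ in that room. The second coordinate $p_i$ of $y_i$ lies within distance $1$ of $\cell(z)$, and hence within bounded distance of $\cell(u)$. By equivariance and cocompactness, $\psi(p_i)$ lies within bounded distance of the value of $\varphi$ on the room. So the points $\zeta f(y_i)$ of a run form a set of uniformly bounded diameter. Together with (1), this proves (2).
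\end{proof}

\begin{prop}\label{corner}
There are $\kappa>0$ and $C$ such that, whenever $t\geq C$ and $r\geq C\Delta(Ct)$, every path $\alpha$ from $H_0$ to $H_1$ outside $B(o,dr)$ satisfies
\[\abs\alpha\geq\frac1C\min\Bigl\{r^2e^{\kappa t},\ \frac{r^3t}{\Delta(Ct)}\Bigr\}.\]
\end{prop}

\begin{proof}
Let $r/4\leq j\leq r/2$, and keep the notation above. The vertex $y_1$ lies on a geodesic from $o$ to $x$, so $y_1\in H_0$. Also $d(o,y_1)\geq r/4$. The vertex $y_m$ lies on a geodesic from $o$ to $x'$, so it is within $d(o,H_1)$ of $H_1$. By Lemma~\ref{xzero}(1), the projection of $f(y_m)$ to $H_0$ is at bounded distance from $o$. Hence some geodesic from $f(y_m)$ to $y_1$ ends with a segment $\gamma\subset H_0$ of length at least $r/5$.

By Lemma~\ref{runs}(1), the points $f(y_i)$ lie along a path of length at most $Cm$ in $X_0$ with the same endpoints. Apply Lemma~\ref{track}. Either
\begin{equation}\label{alt1}
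m_{j+R}=m\geq re^{\kappa t}/C,
\end{equation}
or at least $r/10$ vertices of $\gamma$ lie within $2t$ of some $f(y_i)$.

In the second case, choose at least $r/(10n_0)$ of these vertices at mutual distance at least $n_0$, where $n_0=\lceil C\Delta(Ct)\rceil$. If this constant is large enough, Lemma~\ref{distort} shows that the corresponding points $\zeta f(y_i)$ are at mutual distance at least $t$ in $Z$. List their indices in increasing order. By Lemma~\ref{runs}(2), there are at least $t/C$ mergers between consecutive ones. We may assume $r\geq20n_0$, so \eqref{mergers} gives
\begin{equation}\label{alt2}
m_{j+R}-m_j\geq\frac{rt}{C\Delta(Ct)}.
\end{equation}

Either \eqref{alt1} holds for some $j$ in our range, or \eqref{alt2} holds for all of them. In the latter case we add up \eqref{alt2} over an arithmetic progression with difference $R$. In both cases, every level $l$ with $r/2+R\leq l\leq r$ satisfies
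\[m_l\geq\frac1C\min\Bigl\{re^{\kappa t},\ \frac{r^2t}{\Delta(Ct)}\Bigr\}.\]
Lemma~\ref{covers} completes the proof.
\end{proof}

\section{Divergence of the manifolds}\label{final}

In this section, we combine the two bounds and state the questions that they leave open.

\begin{proof}[Proof of Theorems~\ref{i1} and \ref{i2}]
In case (I), take $t=\kappa^{-1}\log r$ in Proposition~\ref{corner}. Every path from $H_0$ to $H_1$ outside $B(o,dr)$ then has length at least $F_0(r)/C$, where $F_0(r)=r^3/(\log r)^k$. In case (II), take $t=\eta\log r$ with $\eta$ so small that $\Delta(Ct)\leq\sqrt r$. We get the same conclusion with $F_0(r)=r^{2+\epsilon}$, after decreasing $\epsilon$.

Consider a path in $X$ from $g^{-a}o$ to $g^{a'}o$, with $a,a'>0$, that avoids $B(o,2dr)$. Both $a$ and $a'$ are at least linear in $r$. So the path crosses the hyperplanes carried by $H_i$ for all $i$ with $0\leq i\leq r/C$. The subpaths between its first crossings of consecutive hyperplanes have no edges in common. The subpath from $H_i$ to $H_{i+1}$ avoids $B(g^io,dr)$, so it has length at least $F_0(r)/C$. Hence $rF_0(r)\preceq div_g$.

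The element $g$ lies in $\pi_1M$, which is one-ended and has finite index in $G$. The subgroup $H=\langle g\rangle$ is undistorted. Propositions~\ref{tran} and \ref{up} give
\[rF_0(r)\preceq div(\pi_1M,H)\preceq Div(\pi_1M)\preceq rF(r).\]
In case (I) both ends equal $r^4/(\log r)^k$. In case (II) they are $r^{3+\epsilon}$ and $r^{4-\epsilon}$.
\end{proof}

\begin{ques}
For which non-integer $\alpha$ is there a closed Riemannian manifold of nonpositive curvature with divergence exactly $r^\alpha$? Can the divergence of such a manifold be superpolynomial and subexponential?
\end{ques}

\begin{ques}
Our metrics are products near many submanifolds, so they are not real analytic. Does Theorem~\ref{i1} hold for real analytic metrics?
\end{ques}

\end{document}
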